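# Global Arnold diffusion in the planar three-body problem for arbitrary masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the full planar three-body problem has global Arnold diffusion for every choice of three positive masses. On every negative energy level with sufficiently large angular momentum, the eccentricity of the inner binary can be driven through any prescribed sequence of values in $[\eta,1-\eta]$. Throughout, the system stays close to two uncoupled Kepler problems. The proof uses no computer assistance and no genericity assumption.

## 1. Introduction

Arnold [1] conjectured that his instability mechanism applies to the three-body problem. The strongest results known to us are the following.

* **Restricted problem.** Delshams, Kaloshin, de la Rosa and Seara [5] obtained a large drift of angular momentum for an exponentially small mass ratio. Guardia, Paradela and Seara [9] allowed any unequal primaries. Both papers need nearly circular primaries.
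* **Four bodies.** Clarke, Fejoz and Guardia [4] obtained large drifts in the spatial four-body problem.
* **Full three-body problem, one small mass.** Capiński and Gidea [3] gave a computer-assisted proof of an energy drift of size $10^{-11}$. It holds for the Neptune–Triton mass ratio and a third mass at most $10^{-20}$. Xia [14] gave an earlier partial argument for small masses.
* **Full three-body problem, general masses.** For $m_0\ne m_1$, Guardia, Martín, Paradela and Seara [7] constructed horseshoes and oscillatory motions with a nearly circular inner binary. Guardia and Paradela [8] constructed blenders, and orbits whose inner ellipses are locally dense.

These results for the full three-body problem are local in the actions. We prove a global one.

Take the gravitational constant and $m_0+m_1$ equal to $1$. Put $M=1+m_2$ and $c=(M/2)^{1/3}$. Let $x=q_1-q_0$ and $y=q_2-m_0q_0-m_1q_1$ be the Jacobi vectors, viewed in $\mathbb C$. Let $\mathsf e(t)$ be the osculating eccentricity of $x$. After scaling and reflection, every negative energy level has the form

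$$\text{energy}=-\tfrac12m_0m_1,\qquad \text{angular momentum}=m_2\Theta/c,\qquad \Theta\ge0. \tag{1}$$

**Theorem 1.** *Fix any masses $m_0,m_1,m_2>0$, any $\eta\in(0,\frac12)$, and a sense of rotation of the inner binary. There are $\Theta_0,C>0$ with the following property. For every $\Theta\ge\Theta_0$ and every sequence $\mathsf e_1,\mathsf e_2,\dots$ in $[\eta,1-\eta]$, there are a collision-free solution satisfying (1) and times $t_1<t_2<\cdots$ such that*
$$|\mathsf e(t_k)-\mathsf e_k|\le C/\Theta\quad\text{for all }k.$$
*Moreover:*

1. *At all times $|y|\ge c\Theta^2/2$, and the inner semimajor axis is $1+O(\Theta^{-6})$.*
2. *If $|\mathsf e_{k+1}-\mathsf e_k|\ge1/\Theta$, the third body makes $\exp\big((\frac23+o(1))\Theta^3\big)$ revolutions between $t_k$ and $t_{k+1}$.*
3. *The third body arrives parabolically from infinity, and the future motion is oscillatory. For a finite sequence, the third body can instead escape parabolically.*

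Equal masses are allowed, and the drift does not shrink in the integrable limit $\Theta\to\infty$. The threshold $\Theta_0$ depends on $\eta$ and on the masses. We do not claim uniformity as a mass tends to zero, nor a bound on the physical time.

**Method.** As in [5, 9, 12, 14], we use orbits homoclinic to parabolic infinity. Their mean scattering map has an almost invariant function $I$. Drift across a level curve of $I$ is possible if the modulus of the exponentially small splitting is not constant on that curve. At eccentricities of order one, the splitting is hard to compute.

The main new idea is to avoid computing it at real points. We continue each level curve to complex apsidal angles with imaginary part about $\log\Theta$. There the splitting is given by an explicit entire function, and this function has zeros. A zero rules out constant modulus on the real curve, with a quantitative bound. A barrier argument then carries orbits through the points where the splitting may degenerate.

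The study of splitting near a complex singularity goes back to Lazutkin [10]. We also use the Carleman–Bers–Vekua similarity principle. Apart from classical complex analysis, the only quoted result is Neishtadt's theorem, stated in §5.

**Notation.** Constants may depend on the masses and on $\eta$. The symbol $o(1)$ refers to $\Theta\to\infty$. We put
$$\delta=e^{-2\Theta^3/3},$$
and write $O(\delta^{k-})$ for $O(\delta^ke^{o(\Theta^3)})$.

Suppose $f$ is periodic and holomorphic on a strip of fixed width around $\mathbb R$, with $|f|\le F_1$ on the strip and $|f|\le F_0\le F_1$ on $\mathbb R$. The three-lines theorem and Cauchy's estimate give
$$|f^{(k)}|\lesssim F_0\,\big(1+\log(F_1/F_0)\big)^k\quad\text{on }\mathbb R. \tag{2}$$

## 2. Coordinates

Put $\mu=m_1$, $\nu=m_2/(Mm_0m_1)$ and $N=2c^2\nu$. Divide the Hamiltonian and the symplectic form by $m_0m_1$. Then
$$H=\tfrac12|\dot x|^2-\frac1{|x|}+E+V,\qquad E=\nu\Big(\tfrac12|\dot y|^2-\frac M{|y|}\Big),\qquad V=-\frac{m_2}{|y|}F\Big(\frac xy,\frac{\bar x}{\bar y}\Big),$$
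where
$$F(X,X^*)=\sum_{j+k\ge2}\kappa_{j+k}\frac{\Gamma(j+\frac12)\Gamma(k+\frac12)}{\pi\, j!\,k!}X^jX^{*k},\qquad \kappa_n=(1-\mu)^{n-1}-(-\mu)^{n-1}.$$
Condition (1) says that $H=-\frac12$ and that the angular momentum is $N\Theta$.

For $x$ use Delaunay variables $(\ell,L,g,G)$, with $G$ of either sign:
$$x=e^{ig}x_0,\quad x_0=L^2(\cos u-\mathsf e)+iLG\sin u,\quad \ell=u-\mathsf e\sin u,\quad \mathsf e^2=1-G^2/L^2.$$
Let $x_0^*$ be $x_0$ with $i$ replaced by $-i$.

For $y$ use Levi-Civita variables $y=cw^2$, $\dot y=2cp/\bar w$. Define real variables by
$$\bar wp=b(\tau+i),\quad P=|p|^2,\quad \Lambda=b^2(1+\tau^2),\quad \Pi=Nb\log P,\quad \gamma=g-2\arg p+\tau\log P.$$
The outer angular momentum is $Nb$, so $b=\Theta-G/N$. Modulo exact forms, the outer Liouville form is
$$2N\operatorname{Re}(\bar p\,dw)\equiv-Nb\tau\,d\log P+2Nb\,d\arg p.$$
Hence, after reduction by rotations, the Liouville form is
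$$\lambda=L\,d\ell+G\,d\gamma+\Pi\,d\tau.$$
Direct substitution gives
$$H=-\frac1{2L^2}+E+V,\qquad E=\frac{NP(P-1)}\Lambda,\qquad V=-\frac{m_2P}{c\Lambda}F(X,X^*), \tag{3}$$
$$X=\frac{x_0e^{i\gamma}P^{1-i\tau}}{cb^2(\tau-i)^2},\qquad X^*=\frac{x_0^*e^{-i\gamma}P^{1+i\tau}}{cb^2(\tau+i)^2}.$$
Since $|y|=c\Lambda/P$ and $\operatorname{Re}(\bar y\dot y)=2c^2b\tau$, we have the exact identity
$$\frac d{dt}(\Lambda/P)^2=4b\tau. \tag{4}$$

Write $z=(G,\gamma)$ and $T=\tau+\tau^3/3$. The unperturbed parabola is $P=L=1$, $T=t/b^3$. Its singularities are at $t=\pm i\sigma$, where
$$\sigma=\sigma(G)=\tfrac23b^3=\tfrac23\Theta^3+O(\Theta^2).$$
From now on we work on $H=-\frac12$ and use $\ell$ as time. Until §6, a prime denotes the derivative along this flow. The pericentre section is $\Sigma=\{T=0,\ P\text{ near }1\}$.

## 3. The manifolds of parabolic orbits

The real manifolds are classical [11, 13]. We construct them on a large complex domain.

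Let $\mathcal J$ be the compact interval of those $G$, of the chosen sign, with $\sqrt{1-G^2}\in[\eta/2,1-\eta/2]$. Put
$$\mathcal A=\mathcal J\times\{|\operatorname{Im}\gamma|\le\log\Theta\}.$$
Let $\tau(T)$ be the branch that is real on $\mathbb R$, defined on the plane slit vertically outwards from $\pm2i/3$. Set
$$d_\pm=\Theta^3|T\mp\tfrac{2i}3|,\quad d=\min d_\pm,\quad \rho_\pm=\Theta|e^{\pm i\gamma}|,\quad\langle\tau\rangle=1+|\tau|,$$
$$\mathcal D^s=\{(T,\ell,z):\ \ell\in\mathbb R,\ z\in\mathcal A,\ \operatorname{Re}T\ge0,\ |\operatorname{Im}T|\le\tfrac23,\ d_\pm\ge K\rho_\pm^{5/4}\}.$$
Define $\mathcal D^u$ in the same way with $\operatorname{Re}T\le0$.

*Near* a set means on the union of complex polydiscs about its points, of radius $r$ in $\ell,G,\gamma$ and of radius $rd/\Theta^3$ in $T$. The small constant $r$ is decreased finitely many times when we use Cauchy estimates. Then $K$ is fixed large, and finally $\Theta$ is taken large.

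We use three weights:
$$\beta=\sum_\pm\frac{\rho_\pm}{\Theta^3|\tau\mp i|^2},\qquad \hat\beta=\sum_\pm\frac{\rho_\pm^2}{\Theta^5|\tau\mp i|^3},\qquad\tilde\beta=\langle\tau\rangle\beta^2+\frac{\log\Theta}{\Theta^2\langle\tau\rangle^3}.$$
The weight $\beta$ measures the size of $X$ and $X^*$.

The identity $T\mp\frac{2i}3=\frac13(\tau\mp i)^2(\tau\pm2i)$ gives
$$d_\pm\asymp\Theta^3|\tau\mp i|^2\langle\tau\rangle,\qquad d\asymp\Theta|\Lambda|\min|\tau\mp i|.$$
Since $1\lesssim\rho_\pm\lesssim\Theta^2$, near $\mathcal D^{s}$ and $\mathcal D^u$ we have
$$\langle\tau\rangle\beta\lesssim1/K,\qquad\hat\beta\lesssim\Theta^{-1/4},\qquad\hat\beta/\Theta\lesssim\langle\tau\rangle\beta^2,\qquad|\Lambda|\gtrsim\Theta^{1/2}.$$

Consider a ray $T+t/\Theta^3$, $t\ge0$, starting near $\mathcal D^s$. Along it, $d_\pm(t)\asymp d_\pm(0)+t$ and $dt\asymp\Theta|\Lambda||d\tau|$. Summing over dyadic ranges of $|\tau\mp i|$ gives
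$$\int_0^\infty\frac{\beta^2}{|\Lambda|}dt\lesssim\hat\beta,\qquad\int_0^\infty\frac{\beta^2}{|\Lambda|d}dt\lesssim\frac{\beta^2}{|\Lambda|},\qquad\int_0^\infty\frac{\langle\tau\rangle\beta^2}{d}dt\lesssim\tilde\beta. \tag{5}$$
The right sides are evaluated at $t=0$.

Suppose $|E|\le r/(|\Lambda|\langle\tau\rangle)$. Then (3) determines $P=1+O(\Lambda E)$ and $L=1+O(|E|+|V|)$, and $V=O(\beta^2/|\Lambda|)$. Use Hamilton's equations, in particular
$$\dot E=\partial_\tau E\,\partial_\Pi V-\partial_\Pi E\,\partial_\tau V-\partial_GE\,\partial_\gamma V.$$
They give
$$\begin{aligned}T'&=b^{-3}\big(1+O(|\Lambda E|+\langle\tau\rangle\beta^2)\big),& E'&=O\big(\beta^2/(|\Lambda|d)\big),\\ G',L'&=O(\beta^2/|\Lambda|),&\gamma'&=O(|E|/\Theta+\beta^2/|\Lambda|).\end{aligned} \tag{6}$$

**Lemma 2.** *For $(T,\ell,\zeta)$ near $\mathcal D^s$ there is a forward invariant surface $W^s(\zeta)$, given as a graph over $(T,\ell)$. It is holomorphic in all variables, periodic in the angles, and real for real arguments. On it,*
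$$z-\zeta=O(\hat\beta),\qquad E,\ L-1=O(\beta^2/|\Lambda|),\qquad P-1=O(\beta^2).$$

*Proof.* Given $(T_0,\ell_0,\zeta)$, seek $T,E,z$ as functions of $t=\ell-\ell_0\ge0$. Use the norm
$$\sup_{t\ge0}\max\Big\{\frac{|\Theta^3(T-T_0)-t|}{rd},\ \frac{|\Lambda E|}{C_1\beta^2},\ \frac{|z-\zeta|}r\Big\},$$
with the weights evaluated on the ray from $T_0$. Integrate the equation for $T$ from $0$. Integrate those for $E$ and $z$ from infinity, with limits $0$ and $\zeta$.

Choose first $C_1$, then $K$, then $\Theta$ large. By (5) and (6), the integral operator maps the unit ball holomorphically into the ball of radius $1/10$. By Cauchy's estimate it is a contraction on the ball of radius $1/2$. Its fixed point depends holomorphically on the data and satisfies the stated bounds. Uniqueness gives periodicity and reality. It also gives invariance, because a tail of a solution solves the same problem. ∎

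Let $W^s=\bigcup_\zeta W^s(\zeta)$. Since $z=\zeta+o(1)$, we can solve for $\zeta$. Thus $W^s$ is a graph $L=L^s(T,\ell,z)$ carrying first integrals $\zeta^s=(G^s,\gamma^s)$.

We call $(T,\ell,z)$ the *base* variables, and extend functions on $W^s$ to be independent of $L$. The base variables and $L$ are coordinates on the energy level for
$$|L-1|\le r/(|\Lambda|\langle\tau\rangle). \tag{7}$$

**Lemma 3.**

*(a) The form $\lambda-d\ell-G^sd\gamma^s$ is exact on $W^s$.*

*(b) On $W^s$ there is a holomorphic first integral $\theta^s$. It is real for real arguments, vanishes at $T=\ell=0$, and increases by $2\pi$ when $\ell$ does. On $W^s(\zeta)$,*
$$d\theta^s=(1+O(\tilde\beta))\,d\ell-(1+O(\tilde\beta))\,b(\zeta)^3dT.$$

*(c) Put $j^s=1/\partial_\ell\theta^s$, the derivative being taken at fixed $T,\zeta^s$. Put $\mathcal E^s=j^s(L-L^s)$. On (7),*
$$|(\mathcal E^s)'|\lesssim|\Lambda|\langle\tau\rangle|\mathcal E^s|^2.$$

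*Proof.* (a) The pullback of $\lambda$ by the time-$n$ flow differs from $\lambda$ by an exact form. As $n\to\infty$, we have $L\to1$, $z\to\zeta^s$, $\tau=O(n^{1/3})$ and $\Pi=O(n^{-4/3})$. These hold locally uniformly in the complex initial point. By Cauchy's estimate the pullbacks converge to $d\ell+G^sd\gamma^s$.

(b) Put $t=b(\zeta)^3T$. On $W^s(\zeta)$ we have $t'=1+v(t,\ell)$, with $v=O(\langle\tau\rangle\beta^2)$ and $\partial_tv=O(\langle\tau\rangle\beta^2/d)$. Let $J$ be the exponential of the integral of $\partial_tv$ along the forward orbit. By (5), $J=1+O(\tilde\beta)$.

The form $J\,((1+v)d\ell-dt)$ is invariant and annihilates the flow, so it is closed. Letting $T\to+\infty$ shows that its period is $2\pi$. Take $\theta^s$ to be its primitive.

(c) Let $Y$ be the vector field on $W^s$ with $Y\zeta^s=YT=0$ and $Y\theta^s=1$. The flow preserves $Y$ modulo the flow direction. Hence it preserves the covector $\iota_Yd\lambda$ on the energy level.

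By (a), this covector annihilates $TW^s$. Its value on $\partial_L$ is $-Y\ell=-j^s$. It therefore equals $-d\mathcal E^s$ along $W^s$, and so $(\mathcal E^s)'$ vanishes to second order at $L=L^s$. By (6) and Cauchy's estimate, $(\mathcal E^s)'=O(1/(|\Lambda|\langle\tau\rangle))$ on (7). Apply Schwarz's lemma in $L$. ∎

Backward rays give $W^u,L^u,\zeta^u,\theta^u,j^u,\mathcal E^u$ near $\mathcal D^u$, with the same properties.

## 4. The splitting

Put $D=L^u-L^s$. On $\Sigma$, express base functions in the variables $\ell$ and $\zeta=\zeta^s$, and write $\theta=\theta^s$. By Lemma 3(a),
$$D\,d\ell+G^sd\gamma^s-G^ud\gamma^u\quad\text{is exact}. \tag{8}$$
So the maps $\Phi_\ell:\zeta^u\mapsto\zeta^s$ are exact symplectic and $2\pi$-periodic in $\ell$, and they satisfy
$$\partial_\ell\Phi_\ell=(\partial_\gamma D,-\partial_GD)\circ\Phi_\ell. \tag{9}$$

Define $R_\pm=\rho_\pm^{5/4}+\Theta^{5/4}$, so that $R_\pm\lesssim\Theta^{5/2}$. Also define
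$$s=-\frac{\Theta e^{i\gamma}}c,\qquad\Psi(X)=\sum_{n\ge2}\frac{\kappa_nX^n}{n!},\qquad a(s,G)=\frac1{2\pi}\int_0^{2\pi}\Psi(sx_0)e^{-i\ell}d\ell,$$
where $x_0$ is taken at $L=1$.

**Proposition 4.** *For $\zeta$ near $\mathcal A$, let $A_\pm(\zeta)=\frac1{2\pi}\int_0^{2\pi}De^{\mp i\theta}d\ell$. These functions are holomorphic, and complex conjugate for real $\zeta$. They have the following properties.*

*(i) On $\Sigma$, for real $\ell$,*
$$j^sD=A_+e^{i\theta}+A_-e^{-i\theta}+O(\delta^{2-}),\qquad j^u/j^s=1+O(\delta^{1-}).$$

*(ii) $|A_\pm|\le\exp(-\operatorname{Re}\sigma+CR_\pm)$.*

*(iii) For $s$ in a fixed compact subset of $\{|s|\ge1/c\}$,*
$$A_+=e^{-\sigma+\psi}\big(a(s,G)+o(1)\big),$$
*where $\psi$ is continuous in $\zeta$ and $\psi=O(\Theta^{5/4})$.*

*Proof.* **Step 1: a $\bar\partial$-equation.** In $W^s(\zeta)$ take the real two-dimensional cylinder
$$\ell\in\mathbb R/2\pi\mathbb Z,\qquad T\in i(-\tfrac23,\tfrac23),\qquad d_\pm\ge K\rho_\pm^{5/4}.$$
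Both manifolds are defined over it. By Lemma 3(b), $\theta=\theta^s$ maps it onto an annulus in $\mathbb C/2\pi\mathbb Z$. This map is bi-Lipschitz in $(\ell,\Theta^3T)$.

The integral of $\tilde\beta\,\Theta^3|dT|$ is $O(R_+)$ over the upper half of the cylinder and $O(R_-)$ over the lower half. Thus the two boundary curves are $\theta=\ell\mp i\sigma+O(R_\pm)$. The middle circle $T=0$ is $\theta=\ell+o(1)$.

Let $Z=j^uD=-\mathcal E^u$ on the cylinder. In the holomorphic coordinates $(\theta,\ell)$ on $W^s(\zeta)$, the flow is $\partial_\ell$. So on the annulus $\bar\partial Z=Z'\,\bar\partial\ell$. Lemma 3(c) gives
$$\bar\partial Z=qZ,\qquad|q|\lesssim|\Lambda Z|\lesssim\beta^2.$$
Here $q$ is continuous, also in $\zeta$.

Extend $q$ by zero, and let $\varphi$ be its convolution with $\frac1{2\pi}\cot(\theta/2)$. Then $\bar\partial\varphi=q$. The kernel is locally integrable and tends exponentially fast to constants at both ends. After adding a constant to $\varphi$, and writing $\mathsf y=\operatorname{Im}\theta$, we get
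$$\begin{gathered}\varphi=\varphi_0(\mathsf y)+O\Big(\sum_{k\in\mathbb Z}e^{-|k|}\sup_{|\operatorname{Im}\theta_1-\mathsf y-k|\le1}|q(\theta_1)|\Big),\\ \varphi_0(0)=0,\qquad\Big|\frac{d\varphi_0}{d\mathsf y}\Big|\lesssim\sup_{\operatorname{Im}\theta=\mathsf y}|q|.\end{gathered} \tag{10}$$
So $\varphi=O(R_\pm)$ on the two halves, and $\varphi=o(1)$ on the middle circle.

The function $h=e^{-\varphi}Z=\sum h_ke^{ik\theta}$ is holomorphic. Integrating over the boundary curves gives
$$|h_{\pm k}|\le e^{-k(\operatorname{Re}\sigma-CR_\pm)}\qquad(k\ge1). \tag{11}$$
In particular $D=(1+o(1))h_0+O(\delta^{1-})$ on the middle circle.

**Step 2: the mean.** Suppose $|D|\le\varepsilon$ on $\Sigma$, for real $\ell$ and for $\zeta$ in some neighbourhood of $\mathcal A$. By Lemma 2 this holds with $\varepsilon=O(\Theta^{-4})$. Shrink the neighbourhood by $2\varepsilon^{1/4}$.

Then $|\nabla_\zeta D|\lesssim\varepsilon^{3/4}$ along the orbits of (9) that start in the smaller neighbourhood. These orbits are closed and have length $O(\varepsilon^{3/4})$. Integrating (8) along them gives
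$$\int_0^{2\pi}D(\ell,\zeta)\,d\ell=O(\varepsilon^{3/2}).$$
By Step 1, it follows that $|D|\le C\varepsilon^{3/2}+O(\delta^{1-})$.

We iterate this estimate. The total loss of domain is $o(1)$, and we obtain $D,h_0=O(\delta^{1-})$.

**Step 3: proof of (i) and (ii).** By (11), and because $|Z|\le1$ near the ends, both $Z$ and $q$ are $O(\delta^{1-})e^{|\mathsf y|}$ on the whole annulus. Its height is $O(\Theta^3)$. So (10) gives $\varphi=O(\delta^{1-})$ on the middle circle, and there
$$Z=h_0+h_1e^{i\theta}+h_{-1}e^{-i\theta}+O(\delta^{2-}). \tag{12}$$

The function $\theta^u-\theta^s$ is single-valued and $O(\Theta^3)$ on the cylinder. Since $(\theta^u)'$ vanishes at $L=L^u$, Schwarz's lemma gives
$$\bar\partial(\theta^u-\theta^s)=O(\Theta^3|\Lambda Z|)=O(\delta^{1-})e^{|\mathsf y|}.$$
Subtract the corresponding convolution, estimated by (10). What remains is holomorphic and bounded by a power of $\Theta$. Hence $\theta^u-\theta^s$ is constant up to $O(\delta^{1-})$ on the middle circle.

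By (2), its $\ell$-derivative at fixed $\zeta^s$ is $O(\delta^{1-})$. By (9), so is that of $\zeta^u$. This proves $j^u/j^s=1+O(\delta^{1-})$.

Therefore (12) also holds for $j^sD$. Integrate it against $d\theta=d\ell/j^s$. Step 2, with $|\nabla_\zeta D|=O(\delta^{1-})$, gives $\int D\,d\ell=O(\delta^{2-})$, so $h_0=O(\delta^{2-})$. Integrating against $e^{\mp i\theta}d\theta$ gives $A_\pm=h_{\pm1}+O(\delta^{2-})$. This proves (i) and (ii).

**Step 4: proof of (iii).** Constants may now depend on the compact set of values of $s$. Cut the top of the cylinder at $d_+=\mathsf d$, a large constant. Steps 1–3 apply to the shorter cylinder.

Take a base point on the top circle, and the two half-orbits through it in $W^u$ and $W^s$. Put $\chi=(\Lambda/P)^2/(4\Theta)$. By Lemma 2, the initial values of $\chi$ are
$$\chi^{u},\ \chi^s=\mathsf d+O(1/\mathsf d).$$
On bounded time intervals, as $\Theta\to\infty$, we have $\tau\to i$, $L\to1$ and $z-\zeta\to0$. Hence (3) and (4) give
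$$\chi'=i+o(1),\qquad X=sx_0/\chi+o(1),\qquad X^*=o(1).$$
Thus $\sqrt\Theta\,L'=\partial_\ell U+o(1)$, where
$$U(\chi,\ell)=\frac{m_2}{2c}\,\chi^{-1/2}F(sx_0/\chi,0).$$
By (5), times beyond $t_0$ contribute $O(t_0^{-3/2})+o(1)$ to $\sqrt\Theta\int L'$. Therefore $\sqrt\Theta\,(L^{u,s}-1)=\mathcal M^{u,s}(\chi^{u,s},\ell)+o(1)$, where
$$\mathcal M^u=\int_{-\infty}^0\partial_\ell U(\chi+it,\ell+t)\,dt,\qquad\mathcal M^s=-\int_0^\infty\partial_\ell U(\chi+it,\ell+t)\,dt.$$

The energy relation gives $|P^u-P^s|\lesssim|\Lambda D|$. Hence $|\chi^u-\chi^s|\lesssim\mathsf d^{3/2}\sqrt\Theta\,|D|$. Since $\partial_\chi\mathcal M^s=O(\mathsf d^{-5/2})$,
$$\sqrt\Theta\,D\,\big(1+O(1/\mathsf d)\big)=(\mathcal M^u-\mathcal M^s)(\chi^u,\ell)+o(1).$$

The integral $\int_{\mathbb R}e^{ikt}(\chi+it)^{-n-1/2}dt$ vanishes for $k\le0$. For $k>0$ it equals $2\pi k^{n-1/2}e^{-k\chi}/\Gamma(n+\frac12)$. Consequently
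$$\mathcal M^u-\mathcal M^s=\frac{i\sqrt\pi\,m_2}c\sum_{k\ge1}\sqrt k\,e^{k(i\ell-\chi)}\,\frac1{2\pi}\int_0^{2\pi}\Psi\big(ksx_0(\ell_1)\big)e^{-ik\ell_1}d\ell_1.$$
The terms with $k\ge2$ sum to $O(e^{-2\mathsf d})$.

On the top circle, $j^u=1$, $\theta=\theta_*+\ell$, $d\theta/d\ell=1$ and $\varphi=\varphi_*$, all up to $O(1/\mathsf d)$. Here $\theta_*=-i\sigma+O(\Theta^{5/4})$ and $\varphi_*=O(\Theta^{5/4})$ are the values at $\ell=0$. Both are continuous in $\zeta$. Computing $h_1$ on this circle gives
$$h_1=\frac{i\sqrt\pi\,m_2}{c\sqrt\Theta}\,e^{-\mathsf d-\varphi_*-i\theta_*}\big(a(s,G)+O(1/\mathsf d)+o(1)\big).$$
Let $\mathsf d\to\infty$ sufficiently slowly with $\Theta$. This proves (iii). ∎

## 5. The mean scattering map

Put $W(\ell,\zeta)=-i(A_+e^{i\theta}-A_-e^{-i\theta})$, so that $D=\partial_\ell W+O(\delta^{2-})$. Let $S$ be $\Phi_0$ followed by the time-one map of the Hamiltonian $W(0,\cdot)$. Then $S$ is real-analytic and exact symplectic. Integrating (9) gives
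$$\Phi_\ell(\zeta)=S\zeta+(\partial_\gamma W,-\partial_GW)(\ell,S\zeta)+O(\delta^{2-}). \tag{13}$$

**Lemma 5.** *Let $\omega_0=3\pi m_2/(4M)$. For $G$ near $\mathcal J$ and $|\operatorname{Im}\gamma|\le\log\Theta-1$,*
$$S(G,\gamma)=(G,\ \gamma+\omega_0G\Theta^{-3})+O(\Theta^{-4}e^{|\operatorname{Im}\gamma|}).$$

*Proof.* It suffices to treat $\Phi_0$. Follow the half-orbit of $W^u$ that ends at a base point $(0,0,z)$, and then the half-orbit of $W^s$ that starts there. Along them $z$ moves continuously from $\zeta^u$ to $\Phi_0(\zeta^u)$. Denote the total change by $(\Delta G,\Delta\gamma)$.

Put $\iota=\Theta^{-3}e^{2|\operatorname{Im}\gamma|}\lesssim1/\Theta$. Along these orbits,
$$\langle\tau\rangle\beta^2\lesssim\iota/\Theta,\qquad\beta^2/|\Lambda|\lesssim\Theta^{-4},\qquad\int\beta^2/|\Lambda|\,d\ell\lesssim\iota.$$
Hence $z=\zeta^u+O(\iota)$. Also $L$, $P^{1\mp i\tau}$, $b$ and $\tau\mp i$ agree, to relative error $O(\iota/\Theta)$, with their values on the unperturbed parabola with $b=b(\zeta^u)$.

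Insert those values in $V$ and average over the inner phase. Call the result $\bar V(t,z)$, where $t=b^3T$. One integration by parts shows that averaging changes the integrated equations by $O(\Theta^{-4})$. So $z$ solves Hamilton's equations for $\bar V$, with integrated errors $O(\iota^2/\Theta+\Theta^{-4})$ in $G$ and $O(\iota/\Theta)$ in $\gamma$.

Since $dt=b\Lambda\,d\tau$, the monomials $X^n$ and $X^{*n}$ integrate to zero. The mean of $x_0x_0^*$ is $(5-3G^2)/2$. Therefore, near $\mathcal A$,
$$\int_{\mathbb R}\bar V\,dt=-\frac{\pi m_2(5-3G^2)}{8Mb^3}+O(\Theta^{-4}).$$
For real $\gamma$ we have $\iota=\Theta^{-3}$, and the lemma follows in that case.

For complex $\gamma$, write $\bar V=\alpha(t)Q(z)+V_1$. The first term comes from the larger of the two monomials $X^2$, $X^{*2}$. Then $\int\alpha=0$ and $\int|V_1|\,dt=O(\Theta^{-2})$.

Let $\alpha_1(t)=\int_{-\infty}^t\alpha$, and let $X_Q$ be the Hamiltonian field of $Q$. We get $z-\zeta^u=\alpha_1X_Q(\zeta^u)+O(\Theta^{-2})$. Taylor's formula then gives
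$$\Delta G=-\int\partial_\gamma\bar V(t,\zeta^u)\,dt-(X_Q\partial_\gamma Q)(\zeta^u)\int\alpha\alpha_1\,dt+O(\Theta^{-3})=O(\Theta^{-3}),$$
because $\int\alpha\alpha_1=0$. Area preservation now gives $\partial_\gamma\Delta\gamma=O(\Theta^{-3})$.

These bounds hold for $|\operatorname{Im}\gamma|\le\log\Theta$. So for $k\ne0$, the $k$-th Fourier coefficient of $\Phi_0-\mathrm{id}$ is $O(\Theta^{-3-|k|})$. The mean is given by the real case. Summing the Fourier series proves the lemma. ∎

We now use the Hamiltonian form of Neishtadt's theorem [2, 15]. See [6] for a formulation for individual maps.

> There are constants $c_0,C>0$ with the following property. Let a real-analytic exact symplectic map of a cylinder be holomorphic and $\varepsilon$-close to the identity on the complex $r$-neighbourhood of a domain, with $\varepsilon\le c_0r$. Then on that domain the map is within $C\varepsilon e^{-c_0r/\varepsilon}$ of the time-one map of a real-analytic Hamiltonian. The vector field of this Hamiltonian is within $C\varepsilon^2/r$ of the displacement of the map.

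Apply this to $S$ in the coordinates $(G,\gamma/K_1)$, on $|\operatorname{Im}\gamma|\le\log(\Theta/K_1)$. By Lemma 5 we may take $\varepsilon=C/(K_1\Theta^3)$. For a large constant $K_1$, the error is at most $\delta^3$.

After adding a constant, the resulting Hamiltonian satisfies
$$\Theta^3\mathcal H=\omega_0G^2/2+O(\Theta^{-1}e^{|\operatorname{Im}\gamma|}).$$
Let $I$ be the square root of $2\Theta^3\mathcal H/\omega_0$ that is close to $G$. For a large constant $C_0$, on $|\operatorname{Im}\gamma|\le\Upsilon:=\log\Theta-C_0$ we obtain
$$I=G+O(\Theta^{-1}e^{|\operatorname{Im}\gamma|}),\qquad I\circ S-I=O(\delta^2). \tag{14}$$
For each value $I\in\mathcal J$, the level set is a holomorphic periodic graph over this strip:
$$G=G_I(\gamma)=I+O(\Theta^{-1}e^{|\operatorname{Im}\gamma|}).$$

## 6. The splitting has nonconstant modulus on every level curve

**Lemma 6.** *Let $G(s)$ be holomorphic at $s=\infty$, with $G(\infty)\in\mathcal J$. Then $a(s,G(s))$ has isolated zeros of arbitrarily large modulus.*

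*Proof.* Integration by parts gives $a=-\frac i{2\pi}\int e^{-i\ell}\,d\Psi(sx_0)$. The integrand is entire and periodic in the eccentric anomaly $u$. Shift the contour by putting $e^{iu}=\frac{\mathsf e}{1+G}e^{iv}$, with $v$ real. Then
$$x_0=\mathsf e(\cos v-1),\qquad e^{-i\ell}=\frac{1+G}{\mathsf e}\,e^{-i(v-\sin v)}e^{-G\cos v}.$$
Keeping the even part of the integrand, we get
$$a(s,G)=\frac{s(1+G)}\pi\int_0^\pi\sin(v-\sin v)\,\sin v\;e^{-G\cos v}\,\Psi'\big(s\mathsf e(\cos v-1)\big)\,dv,$$
where
$$\Psi'(X)=e^{(1-\mu)X}-e^{-\mu X}.$$

Use $\tilde s=s\,\mathsf e(G(s))$ as a coordinate at infinity. Write $\tilde a(\tilde s)=a(s,G(s))$. For large real $\tilde s$, the factors of the integrand on $(0,\pi)$ behave as follows:

* both sines are positive;
* $\operatorname{Re}e^{-G\cos v}$ is bounded below by a positive constant;
* $\Psi'$ has constant sign.

Since $0<\mu<1$, the function $|\Psi'|$ grows exponentially in both real directions. Hence $|\tilde a|$ grows exponentially as $\tilde s\to+\infty$ and as $\tilde s\to-\infty$.

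On the other hand, $|\tilde a|\le e^{C|\tilde s|}$. If $\tilde a$ had no zeros near infinity, it would equal $\tilde s^k\exp(c_2\tilde s+O(1))$ for some $k\in\mathbb Z$ and $c_2\in\mathbb C$. Then $\tilde a(\tilde s)\tilde a(-\tilde s)$ would grow at most polynomially. This is a contradiction. ∎

For $I\in\mathcal J$ put
$$B(\gamma)=A_+(G_I(\gamma),\gamma),\qquad f(\gamma)=(A_+A_-)(G_I(\gamma),\gamma).$$
For real $\gamma$ we have $f=|B|^2$. Primes on $B$ and $f$ denote $d/d\gamma$, and $\|\cdot\|$ is the supremum over real $\gamma$.

**Proposition 7.** *For large $\Theta$ and all $I\in\mathcal J$,*
$$\|B\|\ge\delta e^{-\Theta^{2.6}},\qquad\|B'\|\le\Theta^{1.3}\|B\|,\qquad\|B''\|\le\Theta^{2.6}\|B\|,$$
$$\|f'\|\ge\delta^2e^{-\Theta^{2.6}},\qquad\|f''\|\le\Theta^{2.6}\|f'\|.$$

*Proof.* It suffices to show that every sequence of pairs $(\Theta,I)$ with $\Theta\to\infty$ has a subsequence on which the bounds hold.

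As functions of $s$, the graphs satisfy $G_I=I+O(1/|s|)$ for $e^{C_0}/c\le|s|\le\Theta/c$. By Montel's theorem, a subsequence converges locally uniformly to a function $G(s)$ as in Lemma 6. Choose a small circle around a large zero of $a(s,G(s))$, with no zero on the circle itself. We can arrange that the corresponding disc lies in $0<\operatorname{Im}\gamma<\Upsilon-1$.

By Proposition 4(iii) and the argument principle, $B$ has a zero $\gamma_*$ in this disc. On its boundary, $|Be^\sigma|\ge e^{-C\Theta^{5/4}}$, where $\sigma=\sigma(G_I(\gamma))$.

By Proposition 4(ii), $|Be^\sigma|\le e^{C\Theta^{5/4}}$ on $-1\le\operatorname{Im}\gamma\le\Upsilon$. The three-lines theorem on $0\le\operatorname{Im}\gamma\le\Upsilon$ therefore gives
$$\|Be^\sigma\|\ge\exp(-C\Theta^{5/4}\log\Theta).$$
For $|\operatorname{Im}\gamma|\le1$ we have $\sigma(G_I(\gamma))=\sigma(I)+O(\Theta)$. This gives $\|B\|\ge\delta e^{-C\Theta^2}$. It also shows that $|B|\le\|B\|\exp(C\Theta^{5/4}\log\Theta)$ on that strip. The bounds on $B'$ and $B''$ follow from (2).

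The function $f-\|B\|^2$ is bounded by $\delta^2e^{C\Theta^{5/2}}$ on $|\operatorname{Im}\gamma|\le\Upsilon$. At $\gamma_*$ its modulus is $\|B\|^2$. A second use of the three-lines theorem gives
$$\big\|f-\|B\|^2\big\|\ge\delta^2\exp(-C\Theta^{5/2}\log\Theta).$$
Since $f$ attains the value $\|B\|^2$ on $\mathbb R$, the same kind of lower bound holds for $\|f'\|$. Finally, apply (2) to $f'$. ∎

## 7. The passage through apocentre

From here on all orbits are real, and $\ell$ is lifted to $\mathbb R$.

**Lemma 8.** *A point of $\Sigma$ with $\mathcal E^s=\varepsilon\in(0,\delta]$ and $\zeta^s=\zeta$ returns to $\Sigma$. The return map is continuous. At the return,*
$$\mathcal E^u=\varepsilon\big(1+O(\varepsilon^{1/5})\big),\qquad\zeta^u=\zeta+O(\varepsilon^{0.7}),\qquad\Delta\ell=c_1\varepsilon^{-3/2}\big(1+O(\varepsilon^{1/5})\big).$$
*The constant $c_1>0$ depends only on the masses.*

*Proof.* Write $O_*$ for bounds that may contain a fixed power of $\Theta$. Put $\langle T\rangle=1+|T|$. Up to such powers, the disc (7) has radius $1/\langle T\rangle$. On it,
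$$V,\ L',\ L^s-1=O_*(\langle T\rangle^{-2}),\qquad z',\ j^s-1,\ \zeta^s-z=O_*(\langle T\rangle^{-1}).$$
Hence $(\mathcal E^s)'=O_*(\langle T\rangle^{-2})$. This function vanishes to second order on $W^s$, so
$$(\mathcal E^s)'=O_*(|\mathcal E^s|^2). \tag{15}$$

The outer Kepler flow conserves $p^2-Ew^2/N$. Let $\varpi$ be its argument, and put $\hat z=(G,g-\varpi)$. Explicitly,
$$g-\varpi=\gamma-\tau\log P-\arg\Big(1-(1-P^{-1})\frac{\tau-i}{\tau+i}\Big).$$
So $\hat z$ extends holomorphically, with $\hat z-z=O(\langle\tau\rangle|P-1|)$. Its time derivative is $\{\hat z,V\}=O_*(\langle T\rangle^{-2})$.

Let $\phi$ be the base function equal to $\zeta^s-\hat z$ on $W^s$. Then $\phi=O_*(\langle T\rangle^{-1})$. The equation $(\hat z+\phi)'=0$ on $W^s$ gives $\partial_\ell\phi=O_*(\langle T\rangle^{-2})$. Therefore $(\hat z+\phi)'=O_*(\langle T\rangle^{-2})$ on all of (7). By Schwarz's lemma,
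$$(\hat z+\phi)'=O_*(|\mathcal E^s|/\langle T\rangle). \tag{16}$$

Follow the orbit until $T=\varepsilon^{-3/4}$. By (15) it remains in (7). By (15) and (16), at that moment
$$E=-\varepsilon\big(1+O_*(\varepsilon^{1/4})\big),\qquad\hat z=\zeta+O_*(\varepsilon^{3/4}). \tag{17}$$
The radius $R=|y|$ then has a value $R_1\asymp\Theta^2\varepsilon^{-1/2}$.

While $R\ge R_1$ and $E<0$, we have $|\dot y|\lesssim R^{-1/2}$ and $\ddot R=-MR^{-2}(1+O_*(1/R))$. Thus $dt\asymp R^2|d\dot R|$.

The rates of change of $\hat z$ and $E$ are $O_*(R^{-3})$ and $O(R^{-9/2})$. Their total changes on this arc are therefore $O_*(R_1^{-3/2})$ and $O(R_1^{-3})$. Hence (17) persists, and the orbit comes back to $R=R_1$.

On this arc $2M/R=(\dot R^2-2E/\nu)(1+O_*(1/R))$ and $\dot\ell=1+O(\varepsilon)$. So the increment of $\ell$ is
$$\big(1+O_*(\varepsilon^{1/4})\big)\int_{\mathbb R}\frac{4M\,dv}{(v^2+2\varepsilon/\nu)^2}=c_1\varepsilon^{-3/2}\big(1+O_*(\varepsilon^{1/4})\big).$$

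The arc ends at $T\sim-\varepsilon^{-3/4}$, inside (7). From there to $\Sigma$, use the unstable versions of (15) and (16). The first and last arcs together take time $O_*(\varepsilon^{-3/4})$. Since $\varepsilon\le\delta$, all powers of $\Theta$ are absorbed in the stated exponents. ∎

## 8. Diffusion

Call a real point $\zeta$ *good* if $|A_+(\zeta)|\ge\delta^{1.2}$, and *bad* otherwise.

Consider a continuous path in $\Sigma$, parametrized by a half-open interval. We say that it *winds at* $\zeta_0$ if $\ell\to+\infty$, $\mathcal E^u\to0$ and $\zeta^u\to\zeta_0$ at its open end.

**Proposition 9.** *Suppose a path winds at $\zeta_0$, where $I(\zeta_0)\in\mathcal J$ and $S\zeta_0$ is good. Choose either sign. Then there are $n_*\asymp\Theta^3$ and a subpath, with relatively compact parameter interval, whose $n_*$-th return winds at a point $\zeta_1$ such that $S\zeta_1$ is good and*
$$\pm\big(I(\zeta_1)-I(\zeta_0)\big)=\delta^{1+o(1)}.$$
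*The $o(1)$ is uniform in the path and in $\zeta_0$.*

*Proof.* We treat the plus sign. The other case is identical.

**Step 1: the reference orbit.** Put $z_n=S^n\zeta_0$, with lifted angle $\gamma_n$. Let $B$ and $f$ belong to the level $I(\zeta_0)$. For $n\lesssim\Theta^3$, the points $z_n$ lie within $O(\delta^{2-})$ of this level. The angles $\gamma_n$ advance monotonically, in steps comparable to $\Theta^{-3}$.

Choose $n_*$ so that $\gamma_1,\dots,\gamma_{n_*}$ cover between one and three turns, and so that $\gamma_{n_*}$ is within one step of a maximum of $|B|$. Call $n$ good or bad according as $z_n$ is. The index $1$ is good by hypothesis. By Proposition 7, $|B|\ge\|B\|/2$ at $\gamma_{n_*}$ and $\gamma_{n_*+1}$, so $n_*$ is good too.

Discard an initial part of the path, so that $|\mathcal E^u|$ and $|\zeta^u-\zeta_0|$ are at most $\delta^2$ on it. For an orbit starting on the path, let $\ell_n$ and $\varepsilon_n$ be the values of $\ell$ and $\mathcal E^s$ at its $n$-th point in $\Sigma$. The starting point has index $n=1$.

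Fix a large number $\ell_*$, and put
$$\varepsilon_*=\delta^{1.5},\qquad u_n=(\varepsilon_n/\varepsilon_*)^{-3/2}-1,\qquad\xi_n=\frac{\ell_n-\ell_*}{c_1\varepsilon_*^{-3/2}}-(n-1),$$
$$k_n(\ell)=2\operatorname{Re}\big(A_+(z_n)e^{i\theta(\ell,z_n)}\big).$$

Suppose $|u_j|\le\frac12$ for all $j<n$, where $n\le n_*$. The map $S$ has Lipschitz constant $1+O(\Theta^{-3})$. So (13) and Lemma 8 give $\zeta^s=z_n+O(\delta^{1-})$ at the $n$-th point.

Now use the identity $\mathcal E^s=j^sD+(j^s/j^u)\mathcal E^u$, together with Proposition 4(i) and Lemma 8. With $\varepsilon_0:=0$, we obtain
$$\varepsilon_n=\varepsilon_{n-1}+k_n(\ell_n)+O(\delta^{1.8}), \tag{18}$$
$$\xi_{n+1}=\xi_n+u_n+O(\delta^{0.3})\qquad\text{if }|u_n|\le\tfrac12. \tag{19}$$

**Step 2: windows.** Put $\varrho_n=\delta^{0.2}(2n_*^2-n^2)$. For $n\le n_*$ these numbers are $o(1)$ and at least $\delta^{0.2}$. They satisfy
$$2\varrho_n-\varrho_{n-1}=\varrho_{n+1}+2\delta^{0.2}.$$
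Define a window $J_n\subset\mathbb R$ for $\ell_n$ as follows.

* If $n$ is good, $J_n$ is an interval between consecutive extrema of $k_n$, at bounded $\ell$-distance from $\xi_n=0$. It contains one zero of $k_n$. We are free to choose which of the two zeros modulo $2\pi$ this is.
* If $n$ is bad, the endpoints of $J_n$ are zeros of $k_n$, at bounded $\ell$-distance from $\xi_n=-\varrho_n$ and $\xi_n=\varrho_n$.

We claim that for each $n\le n_*$ there is a compact subpath with these properties:

* $|u_j|\le\frac12$ for $j<n$;
* $\ell_j\in J_j$ for $j\le n$;
* $\ell_n$ runs from one end of $J_n$ to the other.

For $n=1$ this holds because the path winds. Assume it for some $n<n_*$.

Define a function $\tilde\xi$ on the subpath. Where $|u_n|\le\frac12$, let it be $\xi_{n+1}$ truncated to $[-\frac14,\frac14]$. For smaller values of $\varepsilon_n$, including $\varepsilon_n\le0$, let it be $\frac14$. For larger values, let it be $-\frac14$. By (19), $\tilde\xi$ is continuous. We show that its two end values lie on opposite sides of the next window.

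If $n$ is good, then $\varepsilon_n=\pm2|A_+(z_n)|+O(\varepsilon_*)$ at the two ends, by (18). So $\tilde\xi=\mp\frac14$ there.

If $n$ is bad, then $n\ge2$. At the upper end, up to errors $O(\delta^{0.3})$, we have
$$\xi_n=\varrho_n,\qquad|\xi_{n-1}|\le\varrho_{n-1},\qquad u_n=u_{n-1}=\xi_n-\xi_{n-1}=o(1).$$
Here we used (18), (19) and $k_n(\ell_n)=0$. Hence
$$\xi_{n+1}\ge2\varrho_n-\varrho_{n-1}-O(\delta^{0.3})>\varrho_{n+1}+\delta^{0.2}.$$
In the same way, $\xi_{n+1}<-\varrho_{n+1}-\delta^{0.2}$ at the lower end.

In both cases the intermediate value theorem gives the subpath for $n+1$. This proves the claim.

Since $n_*$ is good, the last subpath has a piece on which $\varepsilon_{n_*}\in(0,\varepsilon_*]$, except at one endpoint, where $\varepsilon_{n_*}=0$. Let $\zeta_1$ be the value of $\zeta^s$ at that endpoint. By Lemma 8, the next return of this piece winds at $\zeta_1$. Since $\zeta_1=z_{n_*}+O(\delta^{1-})$ and $|B(\gamma_{n_*+1})|\ge\|B\|/2$, the point $S\zeta_1$ is good.

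**Step 3: the drift.** Consider the orbit of that endpoint. By Lemma 8, each passage through apocentre changes $I$ by $O(\delta^{1.05})$.

At good indices $k_n(\ell_n)=O(\varepsilon_*)$, by (18). At bad indices $k_n=O(\delta^{1.2})$. On the real domain $W=2\operatorname{Im}(A_+e^{i\theta})$. So (13) and (14) give, at the $n$-th point,
$$I(\zeta^s)-I(\zeta^u)=2\,\partial_GI(z_n)\operatorname{Im}\big(B'(\gamma_n)e^{i\theta}\big)+O(\delta^{1.2}).$$
Here $\partial_GI=1+o(1)$.

At a good index, $e^{i\theta}=\pm i\bar B/|B|+O(\delta^{0.3})$. The sign is determined by the zero of $k_n$ in $J_n$. The increment is then $\pm\partial_GI\,f'(\gamma_n)/|B(\gamma_n)|+O(\delta^{1.2})$. Choose each window so that this main term is nonnegative. The choice depends only on the reference orbit.

At a bad index, $|f'(\gamma_n)|/\|B\|=O(\delta^{1.2-})$. Summing over $n$, we obtain
$$I(\zeta_1)-I(\zeta_0)\ge\frac1{2\|B\|}\sum_{n=1}^{n_*}|f'(\gamma_n)|-3\sum_{n\text{ bad}}|B'(\gamma_n)|-O(\delta^{1.04}). \tag{20}$$

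*Suppose no index is bad.* The steps are $O(\Theta^{-3})$ and $\|f''\|\le\Theta^{2.6}\|f'\|$. So $|f'(\gamma_n)|\ge\|f'\|/2$ for some $n$. By Propositions 4(ii) and 7, the right side of (20) is at least $\delta^{1+o(1)}$.

*Suppose some index is bad.* Then the oscillation of $f$ is at least $\|B\|^2/2$. Also $\|f''\|\lesssim\Theta^{2.6}\|B\|^2$. Comparing the first sum with an integral gives
$$\sum_n|f'(\gamma_n)|\gtrsim\Theta^3\|B\|^2.$$
Let $n<n_1$ be successive bad indices. The function $B$ is $O(\delta^{1.2})$ at both, so Taylor's formula gives
$$|B'(\gamma_n)|\le\|B''\|\,|\gamma_{n_1}-\gamma_n|+O(\Theta^3\delta^{1.2}).$$
Sum these inequalities, and bound the last bad term by $\|B'\|$. This yields
$$\sum_{n\text{ bad}}|B'(\gamma_n)|\lesssim\Theta^{2.6}\|B\|.$$
So the first term of (20) dominates, and the right side is again at least $\delta^{1+o(1)}$.

The matching upper bound follows from $\zeta_1=z_{n_*}+O(\delta^{1-})$. ∎

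**Proof of Theorem 1.** Put $G_k=\pm\sqrt{1-\mathsf e_k^2}$, with the chosen sign. These values stay a fixed distance from the ends of $\mathcal J$. By Proposition 7 there is $\zeta_0$ with $I(\zeta_0)=G_1$ and $S\zeta_0$ good. The circle $W^u(\zeta_0)\cap\Sigma$, traversed indefinitely, winds at $\zeta_0$.

Apply Proposition 9 repeatedly. Steer $I$ to within $O(\delta^{1-})$ of $G_2$, then of $G_3$, and so on, using at least one application for each target. Each new parameter interval has compact closure in the preceding one. So the intervals have a common point.

The orbit of that point makes all the prescribed passages. By (14), $G=G_k+O(1/\Theta)$ at suitable pericentre times $t_k$. Lemma 2 and the proof of Lemma 8 give $L=1+O(\Theta^{-6})$ and $|y|\ge c\Theta^2/2$ at all times. They also show that $G$ stays near $\mathcal J$. So there are no collisions, and $\mathsf e(t_k)=\mathsf e_k+O(1/\Theta)$.

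Each application takes $\asymp\Theta^3$ revolutions and changes $I$ by $\delta^{1+o(1)}$. This gives the count of revolutions.

The orbit starts in $W^u$, so it is parabolic in the past. Before each application, restrict the path to a tail on which the last apocentre is as distant as we wish. The resulting orbit is then unbounded and returns to $\Sigma$ infinitely often, so it is oscillatory. For a finite sequence, take instead the endpoint with $\varepsilon_{n_*}=0$ in the last application. Its orbit lies in $W^s$. ∎
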